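\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}\newcommand{\1}{\mathbf 1}\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}\newcommand{\cT}{\mathcal T}\newcommand{\cJ}{\mathcal J}
\newcommand{\fS}{\mathfrak S}\newcommand{\sC}{\mathsf C}\newcommand{\ee}{\varepsilon}
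\DeclareMathOperator{\Lip}{Lip}\DeclareMathOperator{\Id}{Id}
\renewcommand{\Re}{\operatorname{Re}}

\title{Statistical distribution of Brun expansions with a fixed denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\ge2$, we prove central and local limit theorems for the cost of Brun's Euclidean algorithm on rational points with one given denominator. They follow from a power-saving estimate for complex moments, which we obtain from a transfer operator and a bilinear estimate for the equation $u\cdot v=n$.
\end{abstract}

\maketitle

\section{Introduction}

Brun's algorithm computes the greatest common divisor of $d+1$ integers by repeatedly reducing the largest one modulo the second largest. Let
\[ \cC=\{x\in\R^{d+1}:\ x_0\ge x_1\ge\dots\ge x_d\ge0\}, \]
let $\cX$ be the set of primitive integer vectors in $\cC$, and let $\be=(1,0,\dots,0)$. For $x\in\cX\smallsetminus\{\be\}$, put $m=\lfloor x_0/x_1\rfloor$ and
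\[ Tx=(x_1,\dots,x_j,\ x_0-mx_1,\ x_{j+1},\dots,x_d), \]
where $j\ge1$ is the least index for which this vector lies in $\cC$. We call $(m,j)\in\cA:=\Z_{\ge1}\times\{1,\dots,d\}$ the \emph{digit} of this step, and $m$ its \emph{quotient}. Every orbit ends at $\be$. For instance,
\[ (17,7,5)\to(7,5,3)\to(5,3,2)\to(3,2,2)\to(2,2,1)\to(2,1,0)\to(1,0,0). \]
The successive digits form the Brun continued fraction expansion of $(x_1/x_0,\dots,x_d/x_0)$.

For $d=1$ this is Euclid's algorithm. Heilbronn~\cite{Heilbronn} found its mean number of steps for a fixed denominator $x_0=q$, Porter~\cite{Porter} obtained a power-saving error term, and Bykovskii~\cite{Bykovskii} bounded the variance. Hensley~\cite{Hensley} and Baladi and Vall\'ee~\cite{BV} proved central and local limit theorems after averaging over $q$. A central limit theorem without this average was established very recently by Kim and Lee~\cite{KL}.

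For $d\ge2$, Berth\'e, Lhote and Vall\'ee~\cite{BLV} determined the mean number of steps, and Berth\'e, Cantrell, Lee and Pollicott~\cite{BCLP} proved a central limit theorem and large deviation bounds for digit frequencies. Both works average over the denominator. Heilbronn's theorem has been extended to relative minima of lattices~\cite{Illarionov}, but for Brun's algorithm even the mean for a single denominator was, to our knowledge, unknown.

We solve the fixed-denominator problem for every $d\ge2$. Give the set $\Omega_q=\{x\in\cX:\ x_0=q\}$ the uniform probability $\PP_q$, with expectation $\E_q$ and variance $\mathbb V_q$. Fix a cost $c:\cA\to\R$, not identically zero, with $c(m,j)=O(\log 2m)$. Let $\sC(x)$ be the sum of the costs of the digits of $x$. The choice $c=1$ gives the number of steps.

\begin{theorem}\label{th:distrib}
Let $d\ge2$. There are $\mu,\nu_1,\nu_2\in\R$ and $\sigma,\kappa>0$ such that, for all integers $q\ge2$ and all $y\in\R$,
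\begin{gather*}
\PP_q\Big[\frac{\sC-\mu\log q}{\sigma\sqrt{\log q}}\le y\Big]=\int_{-\infty}^y\frac{e^{-t^2/2}}{\sqrt{2\pi}}\,dt+O\Big(\frac1{\sqrt{\log q}}\Big),\\
\E_q[\sC]=\mu\log q+\nu_1+O(q^{-\kappa}),\qquad \mathbb V_q[\sC]=\sigma^2\log q+\nu_2+O(q^{-\kappa}).
\end{gather*}
If the values of $c$ are integers with greatest common divisor $1$, then uniformly for $k\in\Z$,
\[ \PP_q[\sC=k]=\frac1{\sigma\sqrt{2\pi\log q}}\exp\Big(-\frac{(k-\mu\log q)^2}{2\sigma^2\log q}\Big)+O\Big(\frac1{\log q}\Big). \]
\end{theorem}

\begin{remark}
\begin{itemize}[leftmargin=*]
\item No denominator is excluded, and $\nu_1,\nu_2$ do not depend on the factorization of $q$. The constant $\mu$ is given by~\eqref{eq:mu}.
\item By the local limit theorem, the rate in the first estimate is optimal for the number of steps.
\item The proof does not cover $d=1$. There, as far as we know, the local limit theorem and the next two theorems remain open.
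\end{itemize}
\end{remark}

The estimate behind Theorem~\ref{th:distrib} is a quasi-powers expansion, valid for each $q$.

\begin{theorem}\label{th:moments}
Let $d\ge2$. There are $\kappa>0$ and holomorphic functions $\mathsf U,\mathsf V$ on a disc centred at $0$, with $\mathsf U''(0)>0$, such that uniformly on this disc
\[ \E_q[e^{w\sC}]=\exp\{\mathsf U(w)\log q+\mathsf V(w)\}\,(1+O(q^{-\kappa})). \]
\end{theorem}

The same argument counts expansions with bounded quotients. For $d=1$, their existence is Zaremba's conjecture. It was proved for almost all $q$ by Bourgain and Kontorovich~\cite{BK}; see Shkredov~\cite{Shkredov} and Zhang~\cite{Zhang} for individual $q$. For $d\ge2$ we get an asymptotic formula.

\begin{theorem}\label{th:zaremba}
Let $d\ge2$. There is $\kappa>0$ such that for every sufficiently large $A$, there are $c_A,\vartheta_A>0$ with
\[ \PP_q[\text{all quotients are at most }A]=c_A\,q^{-\vartheta_A}(1+O(q^{-\kappa})). \]
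Moreover $c_A\to1$ and $\vartheta_A\to0$ as $A\to\infty$.
\end{theorem}

\section{Overview}

From now on $d\ge2$ and $D=d+1$. We write $e(t)=e^{2\pi it}$. Implied constants may depend on $d$, $c$ and the fixed small parameters.

\subsection{The algorithm and its dual}

A step with digit $a=(m,j)$ is undone by the unimodular matrix
\[ A_ay=(my_0+y_j,\ y_0,\dots,y_{j-1},y_{j+1},\dots,y_d), \]
which preserves $\cC$. If $y$ lies in the interior $\cC^\circ$, then so does $A_ay$, and the first step applied to $A_ay$ has digit $a$ and result $y$. On row vectors,
\begin{equation}\label{eq:dual}
uA_a=(mu_0+u_1,\ u_2,\dots,u_j,\ u_0,\ u_{j+1},\dots,u_d),
\end{equation}
and this preserves $\cC^*=\{u:\ u_0\ge u_i\ge0\text{ for all }i\}$. This duality underlies the natural extension of the algorithm~\cite{AN}.

We identify a word $\gamma\in\cA^n$ with the matrix $A_{a_1}\cdots A_{a_n}$, whose rows and columns are numbered from $0$. Let $u(\gamma)\in\cC^*$ be its top row and $Q(\gamma)=\gamma_{00}$. Write $[x]=(x_i/x_0)_{i\ge1}$ and $\hat t=(1,t)$. Let $I=\{1\ge t_1\ge\dots\ge t_d\ge0\}$ and $I^*=[0,1]^d$. Define
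\[ h_\gamma(t)=[\gamma\hat t]\quad(t\in I),\qquad h^*_\gamma(\zeta)=[\hat\zeta\gamma]\quad(\zeta\in I^*),\qquad z(\gamma)=h_\gamma^*(0). \]
Then $(\gamma\hat t)_0=Q(\gamma)(1+z(\gamma)\cdot t)\asymp Q(\gamma)$. The next lemma collects elementary facts, most of them classical.

\begin{lemma}\label{lem:words}
There is $\theta\in(0,1)$ such that the following hold for $\gamma\in\cA^n$ with quotients $m_1,\dots,m_n$.
\begin{enumerate}[label=(\roman*)]
\item $\prod m_i\le Q(\gamma)\le\prod(2m_i)$ and $2^n\le(2Q(\gamma))^D$.
\item The sets $h_\gamma(I)$ and $h^*_\gamma(I^*)$ have volume $\asymp Q(\gamma)^{-D}$. As $\gamma$ runs over $\cA^n$, they partition $I$ and $I^*$ respectively, up to null sets.
\item The maps $h_\gamma$ and $h^*_\gamma$ have Lipschitz constants $O(\theta^n)$.
\item Any given vector equals $u(\gamma)$ for $O(1)$ words $\gamma$, of all lengths together.
\end{enumerate}
\end{lemma}

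\begin{proof}
(i) The first claim follows from~\eqref{eq:dual}. Each step of~\eqref{eq:dual} removes one of the $d$ last entries, adds it to a multiple of the leading entry, and inserts the old leading entry. Among $D$ consecutive steps, one must remove an entry inserted during these steps. So the leading entry of any vector of $\cC^*$ at least doubles in $D$ steps.

(ii) For $n=1$, the set $h_{m,j}(I)$ is the closure of the set of points with digit $(m,j)$, and $h^*_{m,j}(I^*)=\{\zeta:\ \zeta_j=\max_i\zeta_i\in[\frac1{m+1},\frac1m]\}$. The partition property follows by induction. The Jacobians are $(\gamma\hat t)_0^{-D}$ and $(\hat\zeta\gamma)_0^{-D}$. Both are $\asymp Q(\gamma)^{-D}$, since $u(\gamma)\in\cC^*$ and $\gamma\be\in\cC$.

(iii) Put $p=h_\gamma(0)$, $z=z(\gamma)$ and $E=(\gamma_{ik}/\gamma_{00}-p_iz_k)_{i,k\ge1}$. Then
\[ h_\gamma(t)=p+\frac{Et}{1+z\cdot t},\qquad h^*_\gamma(\zeta)=z+\frac{E^{\mathsf T}\zeta}{1+p\cdot\zeta}. \]
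So both Lipschitz constants are $\ll\|E\|\ll\operatorname{diam}h_\gamma(I)$. By submultiplicativity, it suffices to show that this diameter tends to $0$ uniformly as $n\to\infty$.

Let $\gamma_k$ be the prefix of length $k$, with columns $b_i^k$ of $\ell^1$ norms $l_i^k$. The vector $l^k=(1,\dots,1)\gamma_k$ lies in $\cC^*$. Put $P_i^k=b_i^k/l_i^k$ and $x=\gamma\be$, and write $x=\gamma_ky^k$ with $y^k\in\cC$. The numbers $y_i^kl_i^k/|x|_1$ have sum $1$, and the largest is the one with $i=0$. Set
\[ F_k=\sum_i\frac{y_i^kl_i^k}{|x|_1}|P_i^k|^2\in[0,1]. \]
By~\eqref{eq:dual}, $P_0^{k+1}=(1-\lambda)P_0^k+\lambda P_1^k$ with $\lambda=l_1^k/l_0^{k+1}\le\frac12$, and
\[ F_k-F_{k+1}=\frac{y_0^{k+1}l_0^{k+1}}{|x|_1}\lambda(1-\lambda)|P_0^k-P_1^k|^2\ge\frac1D|P_0^{k+1}-P_0^k|^2. \]
If $n\ge L^3$, there is therefore a block of times $[k-L,k]$ during which $P_0$ moves by $O(L^{-1/2})$ in total. Each column of $\gamma_k$ either was the leading column at some time of this block, or is a column of $\gamma_{k-L}$. In the second case $l_i^k\ll2^{-L/D}l_0^k$, by the doubling property. For $y\in\cC\smallsetminus\{0\}$, the point $\gamma_ky/|\gamma_ky|_1$ is a convex combination of the $P_i^k$ with weights at most $l_i^k/l_0^k$. It is thus within $O(L^{-1/2})$ of $P_0^k$. Since $h_\gamma(I)\subset h_{\gamma_k}(I)$, the claim follows.

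(iv) We recover the word from its end. If $u=u'A_{m,j}$ with $u'\in\cC^*$, then $u_j=u_0'=\max_{i\ge1}u_i$ and $u_1'=u_0-mu_j\in[0,u_j]$. This leaves at most $2d$ choices, and $u'$ has at least as many zero entries as $u$. The choice is unique unless the maximum is attained twice or $u_j\mid u_0$. In those cases, either $u_1'=0$, or $u'_i=u'_0$ for some $i\ge1$, and then the predecessor of $u'$ acquires a zero. So a backward path has at most $2d$ ambiguous steps. It stops exactly when it reaches $(1,0,\dots,0)$. Hence there are at most $(2d)^{2d}$ words.
\end{proof}

\subsection{Outline of the proof}

We treat all three theorems through multiplicative weights. For $0\le\eta\le1/(4D+4)$ let
\[ \cK_\eta=\{\omega:\cA\to\C:\ |\omega(m,j)|\le(2m)^\eta\}, \]
which is compact in the product topology. Let $\omega(\gamma)$ and $W_\omega(x)$ be the products of $\omega$ over the letters of $\gamma$ and the digits of $x$. Lemma~\ref{lem:words}(i) gives
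\begin{equation}\label{eq:Wbound}
|\omega(\gamma)|\ll Q(\gamma)^{(D+1)\eta},\qquad |W_\omega(x)|\ll x_0^{(D+1)\eta}.
\end{equation}
We must estimate $\Sigma_\omega(q)=\sum_{x\in\Omega_q}W_\omega(x)$ for $\omega=e^{wc}$ and $\omega=\1_{m\le A}$.

As in~\cite{BV}, a transfer operator controls smooth averages of $\Sigma_\omega$. Twisting it by congruences, we can evaluate the sum in which the condition $x_0=q$ is replaced by its major arc approximation. To compare the two sums, we cut each expansion as $x=\gamma y$. Then $x_0=u(\gamma)\cdot y$ and $W_\omega(x)=\omega(\gamma)W_\omega(y)$, so the difference is a bilinear form. Such a cut goes back to Heilbronn, and its use in the circle method to~\cite{BK}.

Heuristically, the dimension enters as follows. Join $u$ of size $U$ to $y$ of size $q/U$ when $u\cdot y=q$. For $d=1$, one side of this graph has essentially bounded average degree, whatever $U$ is, and no cancellation can hold for arbitrary coefficients. For $d=2$, both degrees are powers of $q$ once $U$ is slightly larger than $q^{1/3}$. The main new step is to prove cancellation at that point, for every $q$.

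Section~\ref{sec:series} introduces the generating series, and Section~\ref{sec:operator} studies the transfer operator. Section~\ref{sec:major} evaluates the major arcs, and Section~\ref{sec:bilinear} proves the bilinear estimate. The theorems are deduced in Section~\ref{sec:proofs}.

\section{Expressing the generating series}\label{sec:series}

Let $\mathcal H_r$ be the $L^2$ space of the uniform probability on the primitive vectors of $(\Z/r\Z)^D$. Each $\gamma\in GL_D(\Z)$ acts unitarily by $g\mapsto g\circ\gamma$. Since $SL_D(\Z)$ is transitive on these vectors, only the constants are invariant. Let $\cB_r$ be the space of Lipschitz maps $f:I\to\mathcal H_r$, with norm $\|f\|_\infty+\Lip f$. We have $\cB_r=\cB_1\oplus\cB_r^0$, where $\cB_r^0$ consists of the maps whose values have mean zero.

For $\omega\in\cK_\eta$ and $|\Re s-D|\le\frac12$, define the operator $\LL=\LL_{s,\omega}$ by the case $n=1$ of
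\[ \LL^nf(t)=\sum_{\gamma\in\cA^n}\omega(\gamma)\,(\gamma\hat t)_0^{-s}\,f(h_\gamma t)\circ\gamma. \]
The formula then holds for all $n$. The term of $\LL$ indexed by $(m,j)$ has norm $O(|s|\,m^{\eta-\Re s})$. So $\LL$ is bounded, norm-continuous in $(s,\omega)$ and holomorphic in $s$. It preserves $\cB_1$ and $\cB_r^0$.

For $x\in\cX$, let $f\langle x\rangle$ be the value of $f([x])$ at $x\bmod r$, so that $|f\langle x\rangle|\le r^{D/2}\|f\|_\infty$. The series
\[ Z_{s,\omega}(f)=\sum_{x\in\cX}W_\omega(x)\,x_0^{-s}f\langle x\rangle \]
converges absolutely for $\Re s>D+(D+1)\eta$.

\begin{proposition}\label{prop:series}
There is a linear form $Z^\partial_{s,\omega}$, continuous in $(s,\omega)$ and holomorphic in $s$ for $|\Re s-D|\le\frac12$, with $Z^\partial_{s,\omega}(f)\ll r^{D/2}\|f\|_\infty$, such that
\[ Z_{s,\omega}(f)=Z^\partial_{s,\omega}\big((\Id-\LL_{s,\omega})^{-1}f\big) \]
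whenever $\Re s>D+(D+1)\eta$ and the inverse exists.
\end{proposition}

\begin{proof}
Call $(a,y)\in\cA\times\cX$ \emph{proper} if the first step applied to $A_ay$ has digit $a$. The map $(a,y)\mapsto A_ay$ is a bijection from proper pairs onto $\cX\smallsetminus\{\be\}$. Therefore
\[ Z_{s,\omega}(f-\LL f)=f\langle\be\rangle-\sum_{(a,y)\text{ improper}}\omega(a)W_\omega(y)(A_ay)_0^{-s}f\langle A_ay\rangle=:Z^\partial_{s,\omega}(f). \]
An improper pair has $y\in\partial\cC$, and there are $O(k^{d-1})$ such $y$ with $y_0=k$. As $(A_ay)_0\ge my_0$, the last sum converges normally in the stated range by~\eqref{eq:Wbound}.
\end{proof}

\section{Properties of the transfer operator}\label{sec:operator}

Write $\tau=\operatorname{Im}s$. All bounds in this section are uniform in $r$.

\subsection{Basic inequalities}

Let $\psi(t)=\int_{I^*}(1+\zeta\cdot t)^{-D}d\zeta$. Changing variables by $h_\gamma^*$ and using Lemma~\ref{lem:words}(ii), we get
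\begin{equation}\label{eq:psi}
\sum_{\gamma\in\cA^n}(\gamma\hat t)_0^{-D}\psi(h_\gamma t)=\sum_{\gamma\in\cA^n}\int_{I^*}(\hat\zeta\gamma\hat t)^{-D}d\zeta=\psi(t).
\end{equation}
Suppose that $|\Re s-D|\le\eta$ and $\omega\in\cK_\eta$. Then $|\omega(\gamma)Q(\gamma)^{-s}|\le g(\gamma)Q(\gamma)^{-D}$, where $g(\gamma)=\prod(2m_i)^{2\eta}$. Inserting the factor $(2m)^{4\eta}$ in the case $n=1$ of~\eqref{eq:psi} multiplies the sum by at most some $\ell=\ell(\eta)\ge1$, with $\ell\to1$ as $\eta\to0$ and $\ell(0)=1$. By iteration,
\begin{equation}\label{eq:mass}
\sum_{\gamma\in\cA^n}g(\gamma)^2Q(\gamma)^{-D}\ll\ell^n.
\end{equation}
Together with Lemma~\ref{lem:words}(iii), this yields
\begin{equation}\label{eq:LY}
\|\LL^nf\|_\infty\ll\ell^n\|f\|_\infty,\qquad \Lip(\LL^nf)\ll\ell^n(|s|\,\|f\|_\infty+\theta^n\Lip f).
\end{equation}
When $\eta=0$, we also use $\tilde\LL f=\psi^{-1}\LL(\psi f)$. By~\eqref{eq:psi},
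\begin{equation}\label{eq:normalized}
\tilde\LL^nf(t)=\sum_{\gamma\in\cA^n}p_\gamma(t)\chi_\gamma(t)\,f(h_\gamma t)\circ\gamma,\qquad\chi_\gamma(t)=\omega(\gamma)(\gamma\hat t)_0^{-i\tau},
\end{equation}
where $\sum_\gamma p_\gamma=1$, $p_\gamma\asymp Q(\gamma)^{-D}$ and $|\chi_\gamma|\le1$.

\subsection{Large imaginary parts}

The next bound is of Dolgopyat's type~\cite{Dolgopyat,BV}. Since the cylinders of the algorithm and of its dual both have full total volume, it follows from an $L^2$ estimate, as in the volume bound for the fractal uncertainty principle~\cite{DZ}.

\begin{lemma}\label{lem:large}
There are $\eta,\tau_0>0$ such that $\|(\Id-\LL)^{-1}\|\ll|\tau|^2$ on $\cB_r$ for $|\Re s-D|\le\eta$, $|\tau|\ge\tau_0$ and $\omega\in\cK_\eta$.
\end{lemma}

\begin{proof}
Let $n\asymp\log|\tau|$ be least with $\theta^n\le|\tau|^{-2}$. Suppose that $\|f\|_\tau:=\|f\|_\infty+|\tau|^{-1}\Lip f\le1$. Set
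\[ F(y)=\sum_{\gamma\in\cA^n}\omega(\gamma)Q(\gamma)^{-s}(1+z(\gamma)\cdot y)^{-s}\,f(h_\gamma0)\circ\gamma. \]
Then $\LL^nf=F+O(\ell^n/|\tau|)$, and $F$ varies by $O(\ell^n/|\tau|)$ on each set $h_\gamma(I)$, $\gamma\in\cA^n$. The Cauchy--Schwarz inequality, \eqref{eq:mass} and Lemma~\ref{lem:words}(ii) give
\[ \|\LL^{2n}f\|_\infty^2\ll\ell^n\Big(\int_I|F|^2+\ell^{2n}|\tau|^{-2}\Big). \]
Majorize $\1_I$ by a smooth function supported where $1+z\cdot y\ge\frac12$ for all $z\in I^*$, and expand the square. A pair of words with $z(\gamma)=z$ and $z(\gamma')=z'$ produces the phase $\tau\log\frac{1+z'\cdot y}{1+z\cdot y}$. Its gradient has size $\asymp|\tau||z-z'|$, because $z\mapsto z/(1+z\cdot y)$ is bi-Lipschitz. Its second derivatives are $O(|\tau||z-z'|)$.

After one integration by parts, the pairs with $|z-z'|\ge|\tau|^{-1/2}$ contribute $O(\ell^{2n}|\tau|^{-1/2})$. For the other pairs, use $g(\gamma)g(\gamma')\le g(\gamma)^2+g(\gamma')^2$. By Lemma~\ref{lem:words}(ii) and (iii), the sum of $Q(\gamma')^{-D}$ over the words with $|z(\gamma')-z|<|\tau|^{-1/2}$ is $O(|\tau|^{-d/2})$. So these pairs contribute $O(\ell^n|\tau|^{-d/2})$.

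Thus $\|\LL^{2n}f\|_\infty\ll\ell^{2n}|\tau|^{-1/4}$, and~\eqref{eq:LY} gives $\|\LL^{3n}\|_\tau\ll\ell^{3n}|\tau|^{-1/4}$. For small $\eta$ we have $\ell^{3n}\ll|\tau|^{1/8}$, so this is at most $\frac12$ for large $|\tau|$. The Neumann series then gives $\|(\Id-\LL)^{-1}\|_\tau\ll|\tau|$.
\end{proof}

\subsection{Congruence twists}

We deduce a uniform spectral gap from expansion, in the spirit of~\cite{BGS,MOW}. We use property (T) of $SL_D(\Z)$ for $D\ge3$~\cite[Section~4.2]{BHV}: in a unitary representation without non-zero invariant vectors, every unit vector is moved by a distance $\gg_D1$ by some elementary matrix $E_{ik}$.

\begin{lemma}\label{lem:twist}
Given $\tau_0$, there is $\eta>0$ such that $\|(\Id-\LL)^{-1}\|\ll1$ on $\cB_r^0$ for $|\Re s-D|\le\eta$, $|\tau|\le\tau_0$ and $\omega\in\cK_\eta$.
\end{lemma}

\begin{proof}
Replacing $s$ by $D+i\tau$ and $\omega$ by $\omega/\max(1,|\omega|)$ changes $\LL$ by $O(\eta)$ in norm. So it suffices to treat $\eta=0$. By~\eqref{eq:LY}, there is $M\ge1$ with $\Lip(\tilde\LL^nf)\le M(\|f\|_\infty+\theta^n\Lip f)$. We use the norm $\|f\|_*=\max(\|f\|_\infty,\Lip f/4M)$.

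Let $\ee>0$ be small, and fix $n\ge2$ with $M\theta^n\le\ee$. If $\|f\|_*\le1$, then $\Lip(\tilde\LL^nf)\le2M$. We claim that $\|\tilde\LL^nf\|_\infty\le1-\ee'$ for some $\ee'=\ee'(n,\ee)>0$. This gives $\|\tilde\LL^n\|_*\le1-\ee'$, and hence the lemma.

Suppose that $v=\tilde\LL^nf(t)$ has $|v|>1-\ee'$. In~\eqref{eq:normalized}, $v$ is a mean of vectors $v_\gamma$ of the unit ball, so $\sum p_\gamma(t)|v_\gamma-v|^2\le2\ee'$. Put $A=A_{1,1}$, $\gamma_0=A^{n-2}$ and $\xi=f(h_{\gamma_0}0)\circ\gamma_0$. Let $\gamma$ be any two-letter word with quotients at most $2$. If $\ee'$ is small enough, then
\[ v=v_{\gamma_0\gamma}+O(\ee)=\chi_{\gamma_0\gamma}(t)\,\xi\circ\gamma+O(\ee). \]
So $|\xi|=1+O(\ee)$, and the vectors $\xi\circ\gamma$ agree up to unimodular factors and errors $O(\ee)$. Comparing with $\gamma=A^2$, we find that $\xi'=\xi\circ A$ is fixed, in the same approximate sense, by each matrix $A^{-1}\gamma A^{-1}$.

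These matrices include $A^{-1}A_{2,1}=E_{10}$ and $A_{2,1}A^{-1}=E_{01}$. They also include the $A^{-1}A_{1,j}$, which generate the permutations of the last $d$ coordinates. Every elementary matrix is a word of bounded length in these and their inverses. It is also a commutator of two elementary matrices, and the unimodular factors cancel in a commutator. Hence $|\xi'\circ E_{ik}-\xi'|\ll\ee$ for all $i\ne k$. For small $\ee$ this contradicts property (T), since $\xi'$ has mean zero.
\end{proof}

\subsection{The quasi-inverse}

\begin{lemma}\label{lem:line}
Let $\Re s=D$ and $\omega\in\cK_0$. Then $\Id-\LL$ is invertible on $\cB_1$ unless $(s,\omega)=(D,1)$. In that case, $1$ is an isolated, algebraically simple eigenvalue.
\end{lemma}

\begin{proof}
The unit ball of $\cB_1$ is compact for $\|\cdot\|_\infty$. By Hennion's theorem~\cite{Hennion}, the inequalities~\eqref{eq:LY} then imply that the essential spectral radius is at most $\theta$. So we need only consider solutions of $\tilde\LL f=f$ with $\|f\|_\infty=1$.

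If $|f(t_0)|=1$, then~\eqref{eq:normalized} shows that $|f|=1$ at all points $h_\gamma t_0$. These points are dense, so $|f|=1$ everywhere. Strict convexity now gives $\chi_\gamma(t)f(h_\gamma t)=f(t)$ for all $\gamma$ and $t$. Hence $f^k$ is a solution for the parameters $(D+ik\tau,\omega^k)$. For large $k$, Lemma~\ref{lem:large} forces $\tau=0$. Evaluating at a fixed point of $h_a$ gives $\omega(a)=1$, and then $f$ is constant. There is no Jordan block, because the powers of $\tilde\LL$ are bounded.
\end{proof}

\begin{proposition}\label{prop:inverse}
\begin{enumerate}[label=(\roman*)]
\item There are $\eta_1\in(0,\frac12]$ and a neighbourhood $\cV$ of $1$ in $\cK_{\eta_1/(2D+2)}$ with the following property. For $\omega\in\cV$, the operator $(\Id-\LL_{s,\omega})^{-1}$ on $\cB_r$ is holomorphic for $|\Re s-D|\le\eta_1$, except for a simple pole $s(\omega)$ on the summand $\cB_1$. We have $|s(\omega)-D|\le\eta_1/4$ and $s(1)=D$. The norm of the operator is $O(1+\tau^2)$ for $|s-D|\ge\eta_1/2$. The pole and its residue are continuous in $\omega$, and holomorphic in $w$ when $\omega=e^{wc}$.
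\item If $\cV$ is a compact subset of $\cK_0\smallsetminus\{1\}$, there is $\eta_1\in(0,\frac12]$ such that the same bound holds in the whole strip, with no pole.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:large} and~\ref{lem:twist}, only $\cB_1$ and $|\tau|\le\tau_0$ remain. Part (ii) follows from Lemma~\ref{lem:line} and compactness, and so does part (i) away from $s=D$.

Near $(D,1)$, perturbation of a simple eigenvalue~\cite[Chapters~IV and~VII]{Kato} gives an eigenvalue $\lambda(s,\omega)$ with a rank one projection $\Pi$, such that $(\Id-\LL)^{-1}-\Pi/(1-\lambda)$ is bounded and holomorphic in $s$. At $(D,1)$, the eigenfunction is $\psi$, and Lebesgue measure is the dual eigenvector. As $(A_a\hat t)_0=1/(h_at)_1$, differentiating the eigenvalue equation gives
\begin{equation}\label{eq:ds}
\partial_s\lambda(D,1)=-\int_I\log(1/t_1)\psi(t)\,dt\Big/\int_I\psi(t)\,dt<0.
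\end{equation}
Rouch\'e's theorem and the implicit function theorem give a unique zero $s(\omega)$ of $1-\lambda$ near $D$. It is simple and has the stated regularity.
\end{proof}

\section{The major arcs}\label{sec:major}

Fix $0<\rho\le10^{-5}$ and let $q$ be large. Put $R=q^\rho$ and $K=R^6$. Let $\cF\subset\Q/\Z$ be the set of fractions with denominator at most $R$. Fix a smooth $\varphi\ge0$ with integral $1$, supported in $[-\frac12,\frac12]$. For $k\in\Z$, define
\[ \varphi_q(k)=\frac Kq\varphi\Big(\frac{Kk}q\Big),\qquad\Delta(k)=\varphi_q(k)\sum_{\xi\in\cF}e(\xi k),\qquad\Lambda(k)=\1_{k=0}-\Delta(k). \]
These functions are real, and $\sum_k|\Lambda(k)|\ll R^2$. Let $M_\omega(q)=\sum_{x\in\cX}W_\omega(x)\Delta(x_0-q)$.

\begin{proposition}\label{prop:major}
Let $\cV,\eta_1$ be as in Proposition~\ref{prop:inverse}, and let $\rho\le\eta_1/(D+40)$. In case (ii), $M_\omega(q)\ll q^{d-\eta_1/2}$ for $\omega\in\cV$. In case (i),
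\[ M_\omega(q)=\fS(q)\,\mathfrak a(\omega)\,q^{s(\omega)-1}(1+O(K^{-1}))+O(q^{d-\eta_1/2}). \]
Here $\fS(q)$ does not depend on $\omega$. The function $\mathfrak a(\omega)$ is continuous, and holomorphic in $w$ when $\omega=e^{wc}$.
\end{proposition}

\begin{proof}
For $\xi\in\cF$ of denominator $r$, let $f_\xi\in\cB_r$ be the map, constant in $t$, with $f_\xi\langle x\rangle=e(\xi x_0)$. Let $\mathfrak m(\xi)$ be its mean in $\mathcal H_r$. Mellin inversion gives
\[ M_\omega(q)=\sum_{\xi\in\cF}\frac{e(-\xi q)}{2\pi i}\int_{\Re s=D+\eta_1}Z_{s,\omega}(f_\xi)\,\Phi(s)\,q^{s-1}ds,\qquad\Phi(s)=\int\varphi(y)\Big(1+\frac yK\Big)^{s-1}dy. \]
We have $\Phi(s)\ll(1+|\tau|/K)^{-4}$, and $\Phi(s)=1+O(1/K)$ for bounded $s$. By Propositions~\ref{prop:series} and~\ref{prop:inverse}, we may move the line to $\Re s=D-\eta_1$. The new integrals contribute $O(R^{2+D/2}K^3q^{d-\eta_1})=O(q^{d-\eta_1/2})$.

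In case (i), $Z_{s,\omega}(f_\xi)$ has residue $\mathfrak m(\xi)\mathfrak a(\omega)$ at $s(\omega)$, where $\mathfrak a(\omega)$ is the residue of $Z_{s,\omega}(1)$. We take $\fS(q)=\sum_{\xi\in\cF}e(-\xi q)\mathfrak m(\xi)$.
\end{proof}

\section{The bilinear estimate}\label{sec:bilinear}

\begin{proposition}\label{prop:bilinear}
Let $q^{1/3}R^2\le U\le q^{1/3}R^4$ and $V=2q/U$, and let $n\asymp q$ be a positive integer. Let $\alpha,\beta:\Z^3\to\C$ be bounded by $1$, and supported in $(U,2U]\times[0,2U]^2$ and $[1,V]\times[0,V]^2$ respectively. Then for every $\ee>0$,
\[ \sum_{u,v}\alpha(u)\beta(v)\Lambda(u\cdot v-n)\ll q^{2+\ee}R^{-1/2}. \]
\end{proposition}

The proof uses Linnik's dispersion method and occupies the next four subsections. We put $H=U^3/q\in[R^6,R^{12}]$ and $Y=H^6$. Then $V\asymp U^2/H$ and $Y^7\le U^{1/8}$.

\subsection{Dispersion}

The vectors $u$ with $\gcd(u)>R^3$ involve $O(U^2/R^3)$ pairs $(u_1,u_2)$. Given $u_1,u_2,v_1,v_2$ and $u\cdot v$, the divisor bound leaves $O(q^\ee)$ pairs $(u_0,v_0)$. These $u$ therefore contribute $O(q^{2+\ee}/R)$, and we may assume that $\gcd(u)\le R^3$ on the support of $\alpha$.

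Let $\varpi(v)=\varpi_0(v/V)$, where $\varpi_0\ge\1_{[0,1]^3}$ is smooth and compactly supported. By the Cauchy--Schwarz inequality in $v$, it suffices to prove
\begin{equation}\label{eq:goal}
\sum_{u,u'}\alpha(u)\overline{\alpha(u')}N(u,u')\ll q^\ee\frac{U^4V}R\asymp q^\ee\frac{U^6}{HR},
\end{equation}
where
\[ N(u,u')=\sum_v\varpi(v)\Lambda(u\cdot v-n)\Lambda(u'\cdot v-n)=N_{00}-N_{01}-N_{10}+N_{11}. \]
An index $0$ or $1$ means that the corresponding factor $\Lambda$ is replaced by $\1_{k=0}$ or by $\Delta$.

Let $G=\{(\xi,\xi')\in(\Q/\Z)^2:\ \xi u+\xi'u'\in\Z^3\}$. Let $\fS_{01}$, $\fS_{10}$ and $\fS_{11}$ be the sums of $e(-n(\xi+\xi'))$ over the elements of $G$ with $\xi'\in\cF$, with $\xi\in\cF$, and with both. Each has at most $R^5$ terms. Let $J_{ij}$ be the integral over $v\in\R^3$ analogous to $N_{ij}$, with the Dirac mass in place of $\1_{k=0}$ and $\varphi_q$ in place of $\Delta$. We claim that
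\begin{equation}\label{eq:easy}
N_{ij}=\fS_{ij}J_{ij}+O(q^{-10}),\qquad J_{ij}\ll\frac Kq\cdot\frac{V^2}U\ll\frac KH\qquad(ij\ne00).
\end{equation}
The second bound is clear. For the first, put $F(v)=\varpi(v)\varphi_q(u'\cdot v-n)$. Poisson summation gives
\[ N_{01}=\sum_{\xi'\in\cF}\int_0^1e(-n(\xi+\xi'))\sum_{k\in\Z^3}\hat F(k-\xi u-\xi'u')\,d\xi, \]
and $\hat F$ decays rapidly beyond the scale $K/V$. If $k-\xi'u'\notin\R u$, its distance to this line is at least $1/(R|u|)\ge q^{1/4}K/V$, so these terms are negligible. The other terms have $k-\xi'u'=\xi_0u$ with $(\xi_0,\xi')\in G$. Summing over $\xi_0$ in a class modulo $1$ unfolds the integral to $\R$, and gives $e(-n(\xi_0+\xi'))J_{01}$. The case $10$ is symmetric. In the case $11$ there is no integral, and the non-zero frequencies have size at least $R^{-2}$. This proves~\eqref{eq:easy}.

\subsection{Bad pairs}

Let $B=\left(\begin{smallmatrix}u_0&u_1\\u_0'&u_1'\end{smallmatrix}\right)$ and $b=|\det B|$. If $b\ne0$, write $b=b_0b_1$, where $b_1$ is the product of the primes $p\,\|\,b$ that do not divide $2nu_0u_0'(u_0-u_0')$. Call $(u,u')$ \emph{good} if
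\[ u_0\ne u_0',\qquad b\ge U^2/Y,\qquad b_0\le Y. \]
This condition depends only on $B$.

Fix $u_0\ne u_0'$. Each value of $\det B$ comes from $O(\gcd(u_0,u_0'))$ pairs $(u_1,u_1')$. The possible values of $b_0$ are squarefull away from the primes dividing $2nu_0u_0'(u_0-u_0')$, so $\sum b_0^{-2/3}\ll q^\ee$. Hence $O(q^\ee U^2Y^{-1/3})$ values of $b$ are excluded. Summing over $u_0,u_0',u_2,u_2'$, we find $O(q^\ee U^6H^{-2})$ bad pairs. By~\eqref{eq:easy}, their contribution to~\eqref{eq:goal} through $N_{01},N_{10},N_{11}$ is $O(q^\ee U^6R^{11}H^{-3})$, which is acceptable.

Now consider $N_{00}$. If $u$ and $u'$ are parallel, it vanishes unless $u=u'$. By the divisor bound, the diagonal contributes $O(q^\ee U^2V^2)=O(q^\ee U^4V/H)$.

Otherwise write $u-u'=la$ and $u\times a=g\nu$, with $a,\nu$ primitive and $l,g\ge1$. The solutions $v$ lie in one coset of $\Z\nu$, so $N_{00}\ll1+V/|\nu|$. If $N_{00}\ne0$, some $v=O(V)$ satisfies $v\times(u\times a)=-na$. Therefore
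\[ g\mid n,\qquad \frac V{|\nu|}\ll\frac{Vg}{U|a|}. \]
When $g\le H^{1/2}$ and $|a|\ge UH^{-1/2}$, this ratio is $O(1)$. A term $O(1)$ for each bad pair is acceptable.

It remains to sum $V/|\nu|$ over the other $g$ and $a$. Given these, $l$ takes $O(U/|a|)$ values. The vector $\nu$ is a non-zero point, of length $O(U|a|/g)$, of the plane lattice $a^\perp\cap\Z^3$, which has covolume $|a|$. Each $\nu$ gives $O(U/|a|)$ vectors $u$, so there are $O(U^3/g^2+U^2/g)$ vectors $u$ in all. The sum is thus
\[ \ll V\sum_{\substack{g\mid n,\ 0<|a|\ll U\\ g>H^{1/2}\text{ or }|a|<UH^{-1/2}}}\frac1{|a|^2}\Big(\frac{U^3}g+U^2\Big)\ll q^\ee U^4VH^{-1/2}. \]
This disposes of the bad pairs.

\subsection{Cancellation of the main terms}

For a good pair, $|u\times u'|\ge U^2/Y$, and $G$ is a subgroup of
\[ G_B=\{(\xi,\xi')\in(\Q/\Z)^2:\ (\xi,\xi')B\in\Z^2\}, \]
which has order $b$. Let $\fS_{00}=\sum_Ge(-n(\xi+\xi'))$, and write $N_{00}=\fS_{00}J_{00}+N'$.

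Let $J(k,k')$ be $|u\times u'|^{-1}$ times the integral of $\varpi$ along the line $u\cdot v=k$, $u'\cdot v=k'$. Then $J\ll V/|u\times u'|$ and $\nabla J\ll U/|u\times u'|^2$. We have $J_{00}=J(n,n)$, and the other $J_{ij}$ are averages of $J$ within distance $q/K$ of $(n,n)$. Also $\sum_{\text{good}}|u\times u'|^{-2}\ll U^2\log U$, since for $X\ge1$ there are $O(UX^2)$ vectors $u$ within distance $X$ of $\R u'$. So replacing every $J_{ij}$ by $J_{00}$ costs $O(R^5K^{-1}qU^3\log U)$, which is acceptable.

What is left of $N$ is $N'+J_{00}\mathfrak T$, where
\[ \mathfrak T=\sum_{(\xi,\xi')\in G,\ \xi\notin\cF,\ \xi'\notin\cF}e(-n(\xi+\xi')). \]
Group the terms according to the cyclic subgroup they generate. Such a subgroup, of order $r>R$, corresponds to a point $[a:a']\in\PP^1(\Z/r\Z)$ with $au+a'u'\equiv0\pmod r$. Its generators contribute a Ramanujan sum, of modulus at most $\gcd(r,n(a+a'))$.

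Suppose first that $r\le\sqrt U$. If $J_{00}\ne0$, the identity $v\times(u\times u')=n(u-u')$ holds for some real $v=O(V)$, and so $J_{00}\ll V/(U|u-u'|)$. Good pairs have $|u-u'|\gg U/Y\ge r$. For $X\gg r$, there are $O(U^3X^3r^{-3})$ pairs with $|u-u'|\le X$ satisfying the congruence. The sum of $J_{00}$ over the good pairs satisfying it is therefore $O(U^4Vr^{-3})$. Moreover
\[ \sum_{[a:a']}\gcd(r,a+a')\le\sum_{k\mid r}k\,\frac{|\PP^1(\Z/r\Z)|}{|\PP^1(\Z/k\Z)|}\ll r^{1+\ee}. \]
These $r$ contribute $\ll q^\ee U^4V\sum_{r>R}\gcd(r,n)r^{-2}\ll q^{2\ee}U^4V/R$.

For $r>\sqrt U$, fix a good $B$. The group $G_B$ has $O(Yq^\ee)$ cyclic subgroups. For each of them $\gcd(r,n(a+a'))$ divides $b_0$, because a prime dividing $r$ and $a+a'$ divides $u_0-u_0'$. The subgroup lies in $G$ exactly when $(u_2,u_2')$ lies in a certain lattice of index $r$. This lattice contains the columns of $B$, so it has $O(U^2/r)$ points of size $O(U)$. As $J_{00}\ll VY/U^2$, these $r$ contribute $O(q^\ee U^4VY^3U^{-1/2})$, which is acceptable.

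\subsection{The oscillating terms}

It remains to treat $N'$. Fix a good $B$, and put $z=(u_2,u_2')$ and $\mathbf n=(n,n)$. The vectors counted by $N_{00}$ are $v(z,t)=(B^{-1}(\mathbf n-tz),t)$, where $t\in\Z$ satisfies $tz\equiv\mathbf n\pmod{B\Z^2}$. Poisson summation in $t$ gives $N_{00}=\sum_{h\in\Z}\cT_h(z)\cJ_h(z)$, with
\[ \cT_h(z)=\sum_{\substack{t\bmod b\\ tz\equiv\mathbf n}}e\Big(\frac{ht}b\Big),\qquad\cJ_h(z)=\frac1b\int_\R\varpi(v(z,t))\,e\Big(-\frac{ht}b\Big)dt. \]
We have $\cJ_0=J_{00}$, and $\cT_0=\fS_{00}$ by orthogonality. So $N'$ is the sum over $h\ne0$. Since $B^{-1}=O(Y/U)$, for $z=O(U)$ and every $k\ge0$ we have
\[ \cJ_h(z)\ll_kY(1+|h|/(HY))^{-k},\qquad\nabla\cJ_h(z)\ll Y^2/U. \]
We may therefore restrict to $0<|h|\le Y^2$.

The group $\Z^2/B\Z^2$ is the product of a group of order $b_0$ and the groups $\Z/p\Z$ for $p\mid b_1$. The projection onto $\Z/p\Z$ is $z\mapsto u_0'z_1-u_0z_2$, and it does not vanish at $\mathbf n$. By the Chinese remainder theorem, $\cT_h$ factors accordingly. The first factor has modulus at most $b_0\le Y$. The factor at $p$ is $x\mapsto e(hc_p\bar x/p)$ for some unit $c_p$, with value $0$ at $x=0$.

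Let $L=\lfloor\sqrt U\rfloor$. For $x\in\Z^2$, put
\[ \mathfrak B(x)=\sup_{|a_i|,|a'_j|\le1}\frac1{L^2}\Big|\sum_{1\le i,j\le L}a_ia'_j\cT_h(x+(i,j))\Big|. \]
Two applications of the Cauchy--Schwarz inequality give
\[ \mathfrak B(x)^4\le\frac1{L^4}\sum_{i,i',j,j'}\cT_h(x+(i,j))\,\overline{\cT_h(x+(i',j))}\,\overline{\cT_h(x+(i,j'))}\,\cT_h(x+(i',j')). \]
Average this over $x\in\Z^2/B\Z^2$. The terms with $i=i'$ or $j=j'$ contribute $O(Y^4/L)$. For the others the average factors. If $p\mid b_1$ and $p\nmid h(i-i')(j-j')$, the factor at $p$ is
\[ \frac1p\sum_xe\Big(\frac{hc_p(\bar x-\overline{x+a}-\overline{x+a'}+\overline{x+a+a'})}p\Big),\qquad aa'\not\equiv0\pmod p, \]
where $x$ avoids the four points at which an inverse is undefined. The rational function has only simple poles, and its residue at $0$ is $hc_p$ or $2hc_p$, which is non-zero. Weil's bound, in the form of~\cite[Theorem~2]{MM}, states that a complete sum of such a function is $O(\sqrt p)$ with an absolute constant. At the remaining primes $p\mid b_1$ we bound the factor by $1$. As $b_1\ge U^2/Y^2$, the whole average is
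\[ \ll q^\ee Y^4(|h|L^2/b_1)^{1/2}\ll q^\ee Y^6U^{-1/2}. \]
So $\mathfrak B$ has mean $O(Y^2U^{-1/8})$. The same bound holds for its mean over a square of side $\asymp U$, since each class modulo $B\Z^2$ meets this square in $O(U^2/b)$ points.

For fixed $B$, the coefficient $\alpha(u)\overline{\alpha(u')}$ is a function of $z_1$ times a function of $z_2$. Write $z=x+(i,j)$, average over $1\le i,j\le L$, and replace $\cJ_h(z)$ by $\cJ_h(x)$. This gives
\[ \sum_z\alpha(u)\overline{\alpha(u')}\cT_h(z)\cJ_h(z)\ll U^2\big(Y^3U^{-1/8}+Y^3L/U\big)\ll U^{15/8}Y^3. \]
Summing over $h$ and $B$, the terms $N'$ contribute $O(U^6Y^5U^{-1/8})=O(U^6/Y^2)$. This proves~\eqref{eq:goal}, and with it Proposition~\ref{prop:bilinear}.\qed

\subsection{Application to the algorithm}

\begin{proposition}\label{prop:minor}
If $\eta\le\rho/(8D+8)$, then $\Sigma_\omega(q)=M_\omega(q)+O(q^{d-\rho/4})$ uniformly for $\omega\in\cK_\eta$.
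\end{proposition}

\begin{proof}
The difference is $\sum_xW_\omega(x)\Lambda(x_0-q)$, in which $|x_0-q|\le q/(2K)$ and $W_\omega(x)\ll R^{1/8}$. Let $U_0=q^{1/3}R^2$, and let $U_1\in(U_0R^2/2,U_0R^2]$ be $U_0$ times a power of $2$. Write $x=\gamma y$, where $\gamma$ is the shortest prefix of the expansion of $x$ with $Q(\gamma)>U_0$. We first discard two families, counting their members for each fixed value of $x_0$.

Suppose that $Q(\gamma)>U_1$. Write $\gamma=\gamma'A_a$, $y'=A_ay$ and $u'=u(\gamma')$. Then $u'\cdot y'=x_0$, and for $i\ge1$ we have $u_i'\le U_0$ and $y_i'\le y_0\le2q/U_1$. These $2d$ coordinates leave $O(q^\ee)$ choices for $(u_0',y_0')$. By Lemma~\ref{lem:words}(iv), there are $O(q^{d+\ee}R^{-4})$ such $x$.

Suppose next that $U<Q(\gamma)\le2U\le U_1$ and $y\in\partial\cC$. Put $u=u(\gamma)$ and $V=2q/U$. If $y_0=y_1$, apply the divisor bound to $(u_0+u_1)y_0$. Otherwise $(y_1,\dots,y_d)$ takes $O(V^{d-1})$ values, and we apply it to $u_0y_0$. In both cases there are $O(q^{d+\ee}/V)$ such $x$. Since $\sum|\Lambda|\ll R^2$, both families are negligible.

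The remaining $x$ correspond bijectively to the pairs $(\gamma,y)$ in which $y\in\cX\cap\cC^\circ$, $U_0<Q(\gamma)\le U_1$, and no proper prefix of $\gamma$ has $Q>U_0$. Splitting $Q(\gamma)$ dyadically, we obtain $O(\log q)$ sums
\[ \sum_{u,y}\alpha(u)\beta(y)\Lambda(u\cdot y-q),\qquad U<u_0\le2U,\quad y_0\le V. \]
Here $\|\alpha\|_\infty\|\beta\|_\infty\ll R^{1/8}$, by~\eqref{eq:Wbound} and Lemma~\ref{lem:words}(iv). Fix the coordinates of $u$ and $y$ of index at least $3$, in one of $O(q^{d-2})$ ways, and put $n=q-\sum_{i\ge3}u_iy_i$. As $u_0y_0\ge u\cdot y/D$, the remaining sum vanishes unless $q/(2D)\le n\le q$. Proposition~\ref{prop:bilinear} now bounds the total by $O(q^{d+\ee}R^{-3/8})$.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\subsection{Proof of Theorems~\ref{th:moments} and~\ref{th:zaremba}}

Since $d\ge2$, we have
\[ |\Omega_q|=\frac{q^d}{d!}\prod_{p\mid q}(1-p^{-d})+O(q^{d-1})\asymp q^d. \]
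Take $\cV$ and $\eta_1$ from Proposition~\ref{prop:inverse}(i), then $\rho=\min(10^{-5},\eta_1/(D+40))$ and $\eta=\rho/(8D+8)$. For $\omega\in\cV\cap\cK_\eta$, Propositions~\ref{prop:major} and~\ref{prop:minor} give
\[ \Sigma_\omega(q)=\fS(q)\mathfrak a(\omega)q^{s(\omega)-1}(1+O(K^{-1}))+O(q^{d-\rho/4}). \]
The case $\omega=1$ shows that $\mathfrak a(1)\ne0$, and that $|\fS(q)|\asymp1$ for large $q$. We divide by this case. If $\omega\in\cK_\eta$ is so close to $1$ that $|s(\omega)-D|\le\rho/8$ and $|\mathfrak a(\omega)/\mathfrak a(1)-1|\le\frac12$, we obtain
\begin{equation}\label{eq:master}
\E_q[W_\omega]=\frac{\mathfrak a(\omega)}{\mathfrak a(1)}\,q^{s(\omega)-D}(1+O(q^{-\rho/8})).
\end{equation}
In the same way, case (ii) shows that for each compact $\cV\subset\cK_0\smallsetminus\{1\}$ there is $\kappa>0$ with
\begin{equation}\label{eq:decay}
\E_q[W_\omega]\ll q^{-\kappa}\qquad(\omega\in\cV).
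\end{equation}

Taking $\omega=e^{wc}$ in~\eqref{eq:master} gives the expansion of Theorem~\ref{th:moments}, with $\mathsf U(w)=s(e^{wc})-D$ and $\mathsf V(w)=\log(\mathfrak a(e^{wc})/\mathfrak a(1))$. Cauchy's formula, applied to its logarithm, gives
\begin{equation}\label{eq:cumulants}
\E_q[\sC]=\mathsf U'(0)\log q+\mathsf V'(0)+O(q^{-\kappa}),\qquad\mathbb V_q[\sC]=\mathsf U''(0)\log q+\mathsf V''(0)+O(q^{-\kappa}).
\end{equation}
In particular $\mathsf U''(0)\ge0$. If it vanished, the variance would be bounded, and we would have $|\E_q[e^{it\sC}]|\ge\frac12$ for all $q$ and all small real $t$. This contradicts~\eqref{eq:decay}, because $e^{itc}\not\equiv1$ for small $t\ne0$. Theorem~\ref{th:moments} follows.

The weights $\omega_A=\1_{m\le A}$ tend to $1$ in $\cK_0$. So~\eqref{eq:master} gives Theorem~\ref{th:zaremba}, with $c_A=\mathfrak a(\omega_A)/\mathfrak a(1)\to1$ and $\vartheta_A=D-s(\omega_A)\to0$. Both are real, by uniqueness of the pole and complex conjugation. We have $\vartheta_A\ge0$ since probabilities are bounded, and $\vartheta_A\ne0$ by Lemma~\ref{lem:line}.\qed

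\subsection{Proof of Theorem~\ref{th:distrib}}

Put $\mu=\mathsf U'(0)$ and $\sigma^2=\mathsf U''(0)$. The mean and variance are given by~\eqref{eq:cumulants}. Hwang's theorem~\cite{Hwang} states that an expansion as in Theorem~\ref{th:moments}, with $\mathsf U''(0)\ne0$, implies convergence to the normal law with uniform error $O((\log q)^{-1/2}+q^{-\kappa})$. This is the first assertion.

For the local limit theorem, write
\[ \PP_q[\sC=k]=\frac1{2\pi}\int_{-\pi}^\pi e^{-ikt}\,\E_q[e^{it\sC}]\,dt, \]
and fix a small $t_0>0$. For $t_0\le|t|\le\pi$ we have $e^{itc}\not\equiv1$, so~\eqref{eq:decay} applies. For $|t|\le t_0$, Taylor expansion in Theorem~\ref{th:moments} gives
\[ \E_q[e^{it\sC}]=q^{i\mu t-\sigma^2t^2/2}+O\big((|t|+|t|^3\log q)\,q^{-\sigma^2t^2/4}+q^{-\kappa}\big). \]
The error integrates to $O(1/\log q)$. The first term integrates to the stated Gaussian density, up to a negative power of $q$.\qed

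\subsection{The mean value}

The computation that gave~\eqref{eq:ds} also gives the derivative of $\lambda(D,e^{wc})$ at $w=0$. Differentiating $\lambda(s(e^{wc}),e^{wc})=1$, we find
\begin{equation}\label{eq:mu}
\mu=\sum_{a\in\cA}c(a)\int_{h_a(I)}\psi(t)\,dt\Big/\int_I\log(1/t_1)\,\psi(t)\,dt.
\end{equation}
For $c=1$ this is $d+1$ divided by the entropy of the Brun map, in agreement with the averaged result of~\cite{BLV}.

\end{document}
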